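# A Square Root Phenomenon for Crossing Number: Subexponential Algorithms via Drawing-Based Separators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We address the question of whether the crossing number of an arbitrary graph can be computed in time subexponential in the number of crossings. In Crossing Number, we are given an $n$-vertex graph and an integer $k$, and we ask for a drawing in the plane with at most $k$ crossings. The fastest published algorithm takes time $2^{O(k\log k)}n$, and no bound of the form $n^{O(k^{1-\varepsilon})}$ was known. We give a deterministic algorithm with running time $n^{O(\sqrt k)}$. The exponent $1/2$ is optimal under the Satisfiability Hypothesis. In particular, the crossing number of a graph with $m$ edges can be computed in time $2^{O(m\log n)}$.

The algorithm also accepts edge weights. Combining it with kernelization, we obtain randomized algorithms with running time $2^{O(\sqrt k\log k)}+n^{O(1)}$ for binary tanglegrams and for two-page drawings with a fixed vertex order. Our approach builds on the drawing-based separators that Fomin, Golovach, Inamdar, Saurabh, and Zehavi introduced for drawings on two and three layers.

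## 1 Introduction

Minimizing crossings is a basic task in Graph Drawing [31, 34]. In Crossing Number, the input is a simple graph $G$ with $n$ vertices and $m$ edges, and an integer $k\ge1$. We must decide whether $G$ can be drawn in the plane with at most $k$ crossings. The problem is NP-complete [16], even for planar graphs with one added edge [6].

Grohe [19] proved that the problem is fixed-parameter tractable; see also [22]. The best published dependence on $k$ is due to Lokshtanov, Panolan, Saurabh, Sharma, Xue, and Zehavi [25], whose algorithm takes time $2^{O(k\log k)}n$. Once $k\ge n^{\Omega(1)}$, this is no better than the $n^{O(k)}$ bound obtained by trying all sets of crossings. Since $k$ can be of order $m^2$, both methods give only $2^{O(m^2\log n)}$ in the worst case.

For many problems on planar graphs, the exponent of exhaustive search can be replaced by its square root. To our knowledge, it has been open whether Crossing Number admits such a speed-up, or even any running time $n^{O(k^{1-\varepsilon})}$. The obstacle is that the relevant planar graph is the *solution*, so its separators are not available to the algorithm. Fomin, Golovach, Inamdar, Saurabh, and Zehavi [13] recently overcame this obstacle for drawings on two or three prescribed layers. Our main theorem settles the question for unrestricted drawings.

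**Theorem 1.** *Crossing Number can be solved deterministically in time $n^{O(\sqrt k)}$. The version with positive integer edge weights, in which a crossing costs the product of the two weights, can be solved in time $(n+k)^{O(\sqrt k)}$.*

Trying $k=1,2,\dots$ up to the crossing number, which is at most $m^2$, gives the following.

**Corollary 2.** *The crossing number can be computed in time $2^{O(m\log n)}$. On graphs with crossing number $O(n)$, such as 1-planar graphs and planar graphs with one added edge, it can be computed in time $2^{O(\sqrt n\log n)}$.*

Theorem 1 improves on [25] whenever $k\ge\log^2n$. It is not a fixed-parameter bound, and Crossing Number has no polynomial kernel unless $\mathrm{NP}\subseteq\mathrm{coNP}/\mathrm{poly}$ [20]. It does yield subexponential fixed-parameter algorithms for drawing styles that can be kernelized. We show this for two NP-hard problems.

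- In Binary Tanglegram Layout [5, 12], we are given two rooted binary trees and a perfect matching between their leaves. We must order the children of every inner node so that at most $k$ pairs of matching edges are inverted.
- In Fixed-Order 2-Page Crossing Number [27], we are given a graph with a linear order of its vertices. We must assign the edges to two pages so that at most $k$ pairs of edges share a page and have alternating ends.

For tanglegrams, Böcker, Hüffner, Truss, and Wahlström [2] gave an $O(2^kn^4)$ algorithm, and a subexponential algorithm was known when one tree is fixed [11]. Both problems reduce to Edge Bipartization and hence can be solved in time $1.977^kn^{O(1)}$ [30].

**Theorem 3.** *Binary Tanglegram Layout and Fixed-Order 2-Page Crossing Number have randomized algorithms with running time $2^{O(\sqrt k\log k)}+n^{O(1)}$. They reject every no-instance and accept every yes-instance with probability at least $2/3$.*

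Finally, the square root in Theorem 1 cannot be improved. Because of the recently announced refutations of the Exponential Time Hypothesis, we use the Satisfiability Hypothesis (SH) of Stearns and Hunt [32]; see [28]. The proof adapts a known lower bound for one-sided drawings [23, 29].

**Theorem 4.** *Assuming SH, there is no $\varepsilon>0$ for which Crossing Number can be solved in time $n^{O(k^{1/2-\varepsilon})}$.*

| Problem | Earlier bound | This paper |
|---|---|---|
| Crossing Number | $2^{O(k\log k)}n$ [25] | $n^{O(\sqrt k)}$ |
| Crossing Number, any $k$ | $2^{O(m^2\log n)}$ | $2^{O(m\log n)}$ |
| Binary Tanglegram Layout | $1.977^kn^{O(1)}$ [2, 30] | $2^{O(\sqrt k\log k)}+n^{O(1)}$ |
| Fixed-Order 2-Page Crossing Number | $1.977^kn^{O(1)}$ [30] | $2^{O(\sqrt k\log k)}+n^{O(1)}$ |

*Table 1: Summary of the algorithmic results.*

### 1.1 Our Methods

We take the following plan from [13]. Define a separator in an unknown optimal drawing, balanced with respect to the crossings. Give it enough extra properties that the two sides can be recovered by a few guesses and a propagation process. Then recurse on both sides.

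In a layered drawing, a few lightly crossed edges form such a separator. In an unrestricted drawing, every balanced curve may meet many vertices. Our separator therefore runs along $O(\sqrt k)$ paths of a spanning tree that is fixed in advance. Describing a long curve by the ends of a few canonical paths is in the spirit of the Voronoi separators of Marx and Pilipczuk [26]. The main new point is that a tree of low degree also lets us recover the two sides. A reduction rule for 2-vertex cuts ensures that such a tree exists.

Three further ingredients adapt known ideas.

- Planar separators bounded by a Euclidean norm are due to Gazit and Miller [18] and Djidjev [9]. We prove the version we need by the extremal method of Alon, Seymour, and Thomas [1].
- The link between toughness and low-degree spanning trees comes from Win [33] and Fürer and Raghavachari [14].
- Redrawing a graph along an edge cut, as in Lemma 6, is in the style of Bokal, Chimani, and Leaños [3].

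### 1.2 Other Related Work

Colin de Verdière and Hliněný [8] give fixed-parameter algorithms for many variants of the crossing number. Chuzhoy and Tan [7] give a subpolynomial approximation for graphs of low degree. The surveys [31, 34] cover further variants.

## 2 Technical Overview

**The separator.** Fix a spanning tree $T$ and an optimal drawing. We cut $T$ into $O(k)$ uncrossed subtrees, called cells. Contracting the cells and turning the crossings into vertices gives a plane graph with only $O(k)$ vertices. It has a closed curve through $O(\sqrt k)$ vertices that splits the crossings evenly. When the cells are expanded again, the curve follows one path of $T$ in each visited cell. Each path is determined by its ends, so there are $n^{O(\sqrt k)}$ candidates for the resulting cycle $C$.

**Computation of the separation.** Each bridge of $C$ must be placed inside or outside. For bridges without crossings, propagating the constraints of planarity testing is enough. For the others, we guess the side. Each of them can be traced along $T$ to the center of a visited cell, so a center of degree $d$ in $T$ costs about $d+\log n$ bits. We charge it $1+d/\log n$ in the separator theorem. We therefore need the squares of these charges to sum to $O(k)$.

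**Existence of the tree.** A suitable tree exists if deleting any $\sigma$ vertices leaves $O(\sigma+\sqrt{\sigma k})$ pieces. A sampling argument shows that this can fail only if many cheaply drawable pieces are attached to the same two vertices. We prove that such pieces can be drawn side by side in an optimal drawing. This allows us to split the two vertices.

## 3 Preliminaries and Problem Statement

**Graphs and drawings.** Graphs are loopless unless stated otherwise. They may have parallel edges, and they carry positive integer edge weights $w$. A graph is *2-connected* if it is connected, has at least two edges, and has no cut vertex.

Drawings are on the sphere and in general position, and all curves are piecewise linear. A crossing of $e$ and $f$ costs $w(e)w(f)$, and $\operatorname{cr}(G)$ is the minimum total cost of a drawing. Self-crossings of an edge can be removed by shortcutting, and we always remove them. To *solve* $(G,k)$ is to compute $\min\{\operatorname{cr}(G),k+1\}$. An edge of weight more than $k$ is *heavy*. It is uncrossed in every drawing of cost at most $k$.

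We use the standard facts that $\operatorname{cr}$ is additive over blocks and is unchanged by subdividing an edge into edges of the same weight. It is also unchanged if every edge $e$ is replaced by $w(e)$ parallel edges of weight one. For one inequality, draw the copies side by side. For the other, keep a uniformly random copy of each edge and take expectations.

To *planarize* a pair of edges $e,f$, subdivide each once and identify the two new vertices into a *dummy* vertex. The *price* of this operation is $w(e)w(f)$, and it lowers $\operatorname{cr}$ by at most its price. The *planarization* of a drawing has a dummy vertex at each crossing.

**Bridges.** For $S\subseteq V(G)$, an *$S$-bridge* is either a single edge with both ends in $S$, or a component of $G-S$ together with its edges to $S$ and their ends. Its vertices in $S$ are its *attachments*.

The *bridges of a cycle* $C$ in a connected graph are the $V(C)$-bridges other than the edges of $C$. The attachments of a bridge divide $C$ into closed arcs; a bridge with one attachment has the single arc $C$. Two bridges *avoid* each other if all attachments of one lie in a single arc of the other. This relation is symmetric. Bridges that do not avoid each other *overlap*. If $C$ is uncrossed in a drawing, then two overlapping bridges on the same side of $C$ cross each other [4, Section 10.4].

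**The hypothesis.** SH is equivalent to the statement that, for every $\varepsilon>0$, 3-SAT on formulas with $s$ variables and clauses in total has no $2^{O(s^{1-\varepsilon})}$-time algorithm [28].

**Nooses.** A *noose* of a plane graph is a simple closed curve that meets the graph only in vertices. It may visit a face several times. For a function on vertices, its value on a curve or region is its sum over the vertices contained there.

**Lemma 5.** *Let $H$ be a plane graph, possibly with loops and parallel edges. Let $\ell\colon V(H)\to[1,\infty)$ be a load function and put $R=(\sum_v\ell(v)^2)^{1/2}$. Let $\mu\ge0$ be a mass function on $V(H)$ with total $M>0$. There is a noose $\gamma$ with $\ell(\gamma)\le8R$ such that both open discs bounded by $\gamma$ have mass at most $3M/4$.*

*Proof.* Consider pairs $(\gamma,\Delta)$ in which $\gamma$ is a noose of load at most $8R$, $\Delta$ is one of its open discs, and the *other* open disc has mass at most $3M/4$. A small circle in a face gives such a pair. Choose a pair with the fewest vertices and edges in $\Delta$ and, subject to this, with the least load. Suppose for contradiction that $\mu(\Delta)>3M/4$. Call an arc *normal* if it lies in the closure of $\Delta$ and meets $H$ only in vertices.

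*(i) We have $\ell(\gamma)>7R$.* Suppose not. Take a point $p\in\gamma$ that is not a vertex, and let $\varphi$ be the component of $\Delta\setminus H$ next to $p$.

If the boundary of $\varphi$ contains a vertex $v\in\Delta$, push $\gamma$ from $p$ through $\varphi$ until it touches $v$. The load grows by $\ell(v)\le R$, the other disc gains no mass, and $\Delta$ loses $v$. This is a contradiction.

Otherwise $\varphi$ borders an edge $e$ in $\Delta$ whose ends lie on $\gamma$. Together with an arc in $\varphi$ from $p$ to the middle of $e$, this edge cuts $\Delta$ into three discs. This holds also if $e$ is a loop. One of the discs has mass more than $M/4$. Push its boundary slightly inwards, off $e$. The resulting noose has no new vertices and its disc does not contain $e$, again a contradiction.

*(ii) There are no shortcuts.* Consider a normal arc with distinct ends on $\gamma$ and interior in $\Delta$. We claim that one of the two arcs of $\gamma$ between its ends has no larger load. Otherwise it cuts $\Delta$ into two discs, each bounded by a noose of smaller load than $\gamma$. The mass strictly outside the disc of larger mass is at most $M-\mu(\Delta)/2<3M/4$. This contradicts our choice.

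By (i), and since each vertex has load at most $R$, we can cut $\gamma$ at four non-vertex points into consecutive arcs $A_1,\dots,A_4$, each of load more than $R$. By (ii), a normal arc between opposite arcs can be rerouted along $\gamma$ without increasing its load. It then covers one of the other two arcs, so its load exceeds $R$. The same bound holds for paths of $H$ in the closed disc, since they can be pushed off their edges.

Let $d(v)$ be the least load of a path of $H$ in the closed disc from $A_1$ to $v$, including both ends. For $0<t\le R$, let
$$Z_t=\{v: d(v)-\ell(v)<t\le d(v)\}.$$
On any $A_1$–$A_3$ path in the closed disc, the first vertex with $d(v)\ge t$ exists and belongs to $Z_t$. By planar duality, some normal arc from $A_2$ to $A_4$ has all its vertices in $Z_t$. Hence $\ell(Z_t)>R$, and
$$R^2<\int_0^R\ell(Z_t)\,dt\le\sum_v\ell(v)^2=R^2,$$
a contradiction. ∎

## 4 Subexponential Algorithm for Crossing Number

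In this section we prove Theorem 1. Until Section 4.5, $G$ is a 2-connected weighted graph with $m$ edges, and $k\ge1$.

### 4.1 Setting Up

#### Parallel bridges

Let $B$ be a connected graph with two distinguished vertices $x,y$. A drawing of $B$ is *flat* if $x$ and $y$ lie on a common face. The *flat cost* of $B$ is the least cost of a flat drawing.

By cutting the sphere along an $x$–$y$ arc in the common face, we view a flat drawing as lying in a disc whose boundary it meets only in $x$ and $y$. Its *width* is the least number of times that an arc across the disc, separating $x$ from $y$ and avoiding vertices and crossings, meets the drawing. By Menger's theorem and planar duality, the width equals the maximum number of edge-disjoint $x$–$y$ paths in the planarization.

**Lemma 6.** *Suppose that $B$ has unit weights and flat cost at most $s$, and that a minimum $x$–$y$ edge cut has $\lambda$ edges. Then $B$ has a flat drawing of width at most $\lambda$ with at most $3s$ crossings.*

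*Proof.* Take a flat drawing with at most $s$ crossings, and $\lambda$ edge-disjoint paths directed from $x$ to $y$. At each vertex other than $x,y$, pair the incoming and outgoing path edges so that no two pairs alternate in the cyclic order. To do so, repeatedly pair and remove an incoming and an outgoing edge that are consecutive.

Following these pairs from $x$ gives $\lambda$ edge-disjoint trails to $y$. They can be pulled apart at their inner vertices without creating crossings. Let $(V_x,V_y)$ be a minimum cut with $x\in V_x$. Each trail contains exactly one cut edge.

Take two copies of the drawing. In the first, keep $B[V_x]$ and the part of each trail from its cut edge to $y$, pulled apart at the inner vertices. In the second, keep $B[V_y]$ and the part of each trail from $x$ through its cut edge, again pulled apart. Each copy has at most $s$ crossings.

Remove a small neighborhood of $y$ from the first disc and of $x$ from the second. Join the two discs by a rectangle, and connect corresponding trails by straight segments in it. This is a flat drawing of $B$ of width at most $\lambda$.

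Two segments cross only if their trails leave $x$ and enter $y$ in different top-to-bottom orders. Such trails cross in the original drawing. Hence the rectangle contains at most $s$ crossings. ∎

**Reduction Rule 1.** Suppose that, for distinct vertices $x,y$ and an integer $0\le s\le\sqrt k$, at least $6s+4$ of the $\{x,y\}$-bridges have flat cost at most $s$. Choose two of them. Detach these two from $x$ and $y$, and attach them instead to new vertices $x'$ and $y'$, respectively. Add edges $xx'$ and $yy'$ of weight $k+1$.

**Lemma 7.** *The rule preserves 2-connectivity and $\min\{\operatorname{cr}(G),k+1\}$. It can be applied exhaustively in time $(mk)^{O(\sqrt k)}$, and the final graph has at most $3m$ edges.*

*Proof.* Let $\widehat G$ be the result of one application. It consists of two 2-connected graphs joined by two disjoint edges, so it is 2-connected. If $\operatorname{cr}(\widehat G)\le k$, then the new edges are uncrossed in an optimal drawing. Contracting them shows that $\operatorname{cr}(G)\le\operatorname{cr}(\widehat G)$.

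We next show that $\operatorname{cr}(\widehat G)\le\operatorname{cr}(G)$. Let $B_1,\dots,B_t$, with $t=6s+4$, be bridges of flat cost at most $s$, where $B_1,B_2$ are the chosen ones. Let $G_0$ consist of $x$, $y$, and all remaining bridges. Replace all weights by parallel unit edges, and take an optimal drawing $D$.

Let $p$ be the least number of times that an $x$–$y$ arc crosses the drawing of $G_0$. Let $\theta_i$ be the maximum number of edge-disjoint $x$–$y$ paths in the planarization of the drawing of $B_i$. Then $B_i$ crosses $G_0$ at least $p\theta_i$ times. Also, $\theta_i$ is at least the size of a minimum $x$–$y$ edge cut of $B_i$.

For each $i$ we choose a flat drawing of $B_i$ of width at most $\theta_i$. If $D$ draws $B_i$ flat, we keep that drawing. Otherwise Lemma 6 gives one with at most $3s$ crossings.

Suppose that the second case occurs $b$ times. A bridge that is not drawn flat crosses each of the other $t-1$ bridges, since each of them contains an $x$–$y$ path. Hence $D$ has at least $b(t-1)/2\ge3sb$ crossings between distinct $B_i$.

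Now erase $B_1,\dots,B_t$, and take an $x$–$y$ arc that crosses $G_0$ exactly $p$ times. Insert the chosen drawings in thin discs side by side along this arc, in the order $1,\dots,t$. Stretch each at its narrowest place, so that at most $\theta_i$ strands of $B_i$ run along the arc and the rest lies near $x$ or $y$.

The number of crossings involving $G_0$ does not increase. All crossings between distinct $B_i$ disappear, and at most $3sb$ are added within them. So the new drawing is optimal. In it, the edges of $B_1\cup B_2$ are consecutive around $x$ and around $y$. Splitting these two vertices gives a drawing of $\widehat G$ with no further crossings.

Each application splits two vertices, leaving at least two old edges on each part. It therefore lowers $\sum_v\max\{\deg(v)-3,0\}\le2m$ by two. So there are at most $m$ applications, and each adds two edges.

Finally, to test whether a bridge has flat cost at most $s$, try all sequences of planarizations of total price at most $s$. For each, add the edge $xy$ and test planarity. This takes time $(mk)^{O(\sqrt k)}$. ∎

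From now on, we assume that the rule does not apply to $G$.

**Lemma 8.** *If $\operatorname{cr}(G)\le k$, then every set $S$ of $\sigma\ge1$ vertices has at most $116\sigma+59\sqrt{\sigma k}$ bridges.*

*Proof.* For $\sigma=1$ there is one bridge. Let $\sigma\ge2$, so that every bridge has at least two attachments. Fix a drawing of cost at most $k$.

*Bridges at one pair.* We claim that any $t\ge16$ bridges with the same two attachments induce a subdrawing of cost $\kappa\ge t^2/96$. Put
$$s=\min\{\lfloor(t-8)/12\rfloor,\lfloor\sqrt k\rfloor\}.$$
At most $6s+3<t/2$ of these bridges have flat cost at most $s$. Each of the others either is drawn flat, at cost at least $s+1$, or crosses all $t-1\ge s+1$ remaining bridges. Hence $\kappa\ge t(s+1)/4$.

If $s=\lfloor(t-8)/12\rfloor$, then $s+1\ge t/24$. Otherwise $s+1>\sqrt k$, and $\kappa\le k$ gives $t<4\sqrt k<4(s+1)$. In both cases the claim follows.

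*Bridges with two attachments.* Suppose that there are $t$ of these in total. Choosing a path through each gives a multigraph on $S$ with $t$ edges, drawn with at most $k$ crossings. Bridges at different pairs are edge-disjoint, so by the claim the multigraph has at most $48k+7t$ pairs of parallel edges.

As in the usual proof of the crossing lemma, keep each edge independently with probability $\rho$. Delete one edge from each surviving crossing pair and each surviving parallel pair. What remains is simple and planar, so
$$\rho t-\rho^2(49k+7t)\le3\sigma .$$
If $t\ge112\sigma$, take $\rho=8\sigma/t\le1/14$. This gives $\sigma\le49\rho^2k$, that is, $t\le56\sqrt{\sigma k}$.

*Bridges with at least three attachments.* Suppose that there are $t$ of these. Each contains a subdivided $K_{1,3}$ that meets $S$ exactly in its leaves. So $G$ contains a subdivision of a simple bipartite graph with $S$ on one side and $t$ centers of degree three on the other. An optimal unweighted drawing of that graph has at most $k$ crossings, and none of them is between adjacent edges.

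Keep each center independently with probability $\rho$. The edge bound for planar bipartite graphs gives
$$3\rho t-\rho^2k\le2(\rho t+\sigma).$$
If $t\ge4\sigma$, take $\rho=4\sigma/t$ to get $t\le\sqrt{8\sigma k}$.

Adding the bounds for the two kinds of bridges proves the lemma. ∎

#### The spanning tree

Let $G^*$ be obtained from $G$ by subdividing every edge $2k$ times. Put $N=|V(G^*)|$ and $L=\lceil\log_2N\rceil+470$. Given a spanning tree $T$ of $G^*$, define the *load* of a vertex by
$$\ell(v)=1+\deg_T(v)/L.$$

**Lemma 9.** *In time $N^{O(1)}2^{O(\sqrt k)}$ we can either conclude that $\operatorname{cr}(G)>k$, or find a spanning tree $T$ of $G^*$ with the following property. If $\operatorname{cr}(G)\le k$, then $\sum_{v\in Y}\ell(v)^2=O(k)$ for every set $Y$ of at most $8k$ vertices.*

*Proof.* Call $T$ *locally optimal* if no exchange of a single edge lowers $\Phi(T)=\sum_v3^{\deg_T(v)}$. Suppose that $\operatorname{cr}(G)\le k$ and that $T$ is locally optimal. Let $S_d$ be the set of vertices of degree at least $d$ in $T$.

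Consider $d\ge470$ such that $\sigma=|S_d|\ge1$ and $|S_{d-1}|\le2\sigma$. Let $uv$ be an edge of $G^*-S_{d-1}$. The $u$–$v$ path in $T$ contains no vertex $z\in S_d$. Otherwise, exchanging an edge of this path at $z$ for $uv$ would change $\Phi$ by at most $4\cdot3^{d-2}-2\cdot3^{d-1}<0$. Hence every component of $G^*-S_{d-1}$ lies within one component of $T-S_d$.

The forest $T-S_d$ has at least $(d-2)\sigma$ components, and at most $\sigma$ of them are contained in $S_{d-1}$. So $G^*-S_{d-1}$ has at least $(d-3)\sigma$ components. We have $S_{d-1}\subseteq V(G)$, and these components correspond to the $S_{d-1}$-bridges of $G$. Lemma 8 gives
$$(d-3)\sigma\le232\sigma+84\sqrt{\sigma k},\qquad\text{and so}\qquad \sigma\le168^2k/d^2 .$$

Now let $d\ge2L$ be arbitrary with $S_d\ne\emptyset$. A nonempty set cannot double in size more than $\log_2N$ times. So some $d'$ with $d-\lceil\log_2N\rceil\le d'\le d$ satisfies $|S_{d'-1}|\le2|S_{d'}|$. Since $d'\ge\max\{d/2,470\}$, we obtain
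$$|S_d|\le|S_{d'}|\le336^2k/d^2 .$$

Thus $T$ has maximum degree at most $d_0=\max\{2L,336\sqrt k\}$. Moreover, for $d\ge2L$, the squares of the degrees in the range $[d,2d)$ sum to $O(k)$. At most $L$ such ranges are needed, so the vertices of $S_{2L}$ contribute $O(kL/L^2)=O(k)$ to $\sum\ell(v)^2$. Every other vertex has load less than $3$. Hence $T$ has the stated property.

The algorithm of Fürer and Raghavachari [14] finds, in polynomial time, a spanning tree whose maximum degree exceeds the minimum possible by at most one. If this degree exceeds $d_0+1$, then $\operatorname{cr}(G)>k$. Otherwise $\Phi\le N3^{d_0+1}$, and at most that many improving exchanges lead to a locally optimal tree. ∎

We fix the tree $T$ given by Lemma 9.

### 4.2 Step 1: Divide

**Definition 10.** A *separator* consists of the following.

1. A set $\Pi$ of disjoint pairs of edges of $G^*$. We planarize these pairs and write $\operatorname{price}(\Pi)$ for their total price.
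2. A cyclic sequence $P_1,\dots,P_r$, with $r\ge1$, of vertex-disjoint directed paths. Each is either a single dummy vertex, or a path of $T$ that uses no edge of $\Pi$. A path of $T$ may be a single vertex.
3. A set $Z\subseteq V(G^*)$ and a set $Q\subseteq E(G^*)$.

Join the last vertex of each $P_i$ to the first vertex of the next path by a new path with three edges. This closes a cycle $C$. Give all edges of $C$ weight $k+1$, and call the resulting graph $G'$.

A bridge of $C$ in $G'$ is *marked* if it contains an edge of $Q$, or an edge of $T$ incident with $Z$. The separator is *small* if $|\Pi|$, $r$, $|Q|$, and $\ell(Z)$ are all at most $\alpha\sqrt k$. Here $\alpha$ is a sufficiently large absolute constant.

**Lemma 11 (Separator Lemma).** *If $1\le\operatorname{cr}(G)\le k$, then there are a small separator and a drawing $D'$ of $G'$ such that:*

*(a) $C$ is uncrossed;*

*(b) the costs $k_1,k_2$ on the two sides of $C$ satisfy $k_1,k_2\le3k/4$ and $k_1+k_2+\operatorname{price}(\Pi)=\operatorname{cr}(G)$;*

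*(c) every bridge of $C$ that contains a crossed edge is marked.*

*Proof.* Take an optimal drawing of $G$. Each edge has at most $k$ crossings, and we put its $j$-th crossing between its subdivision vertices $2j-1$ and $2j$. In the resulting drawing $D$ of $G^*$, the crossed edges form a matching, each is crossed once, and their ends have degree two. Let $X$ be the set of these ends, so that $0<|X|\le4k$.

*Cells.* Let $T_X$ be the minimal subtree of $T$ containing $X$. Let $Y$ consist of $X$ and the vertices of degree at least three in $T_X$. All leaves of $T_X$ lie in $X$, so $|Y|\le8k$.

The set $Y$ divides $T_X$ into $|Y|-1$ paths, called *segments*. Delete one edge of each segment from $T$. The $|Y|$ remaining subtrees are the *cells*. Each contains exactly one vertex of $Y$, its *center*. Every vertex of a segment lies in the cell of one of the two ends of that segment. No edge of a cell is crossed, because a crossed edge has both ends in $Y$.

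*The noose.* Contract every cell in the planarization of $D$, keeping loops and parallel edges. This gives a connected plane graph $H$. Give the cell with center $y$ load $\ell(y)$ and mass zero. Give each dummy vertex load one and mass equal to the cost of its crossing.

By Lemmas 5 and 9, there is a noose $\gamma$ of load $O(\sqrt k)$ with mass at most $\frac34\operatorname{cr}(G)$ on each side. It visits at least one vertex, since otherwise all of $H$ would lie on one side. Let $\Pi$ be the set of crossing pairs that it visits, and let $Z_0$ be the set of centers of the cells that it visits.

*The cycle.* Expand each vertex of $H$ that represents a cell into a thin disc around that cell. For $y\in Z_0$, the noose meets the boundary of the disc of $y$ in two points. Inside this disc, the drawing consists of the cell and of edge stubs leading to the boundary. Every region of the disc is therefore incident with a vertex of the cell.

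Join each of the two points through its region to a vertex of the cell. If both points lie in the same region, join them to the same vertex by internally disjoint arcs. Let $P_y$ be the path in the cell between the chosen vertices.

Doing this for all $y\in Z_0$ turns $\gamma$ into a simple closed curve. It meets $D$ exactly in the paths $P_y$ and the crossings of $\Pi$, and it splits the other crossings as $\gamma$ does. Take these paths and dummy vertices, in their order along the curve, as $P_1,\dots,P_r$. Draw the new paths of Definition 10 along the rest of the curve. This gives a drawing $D'$ satisfying (a) and (b).

*The marks.* Let $Z$ consist of $Z_0$ and the ends of the edges of $\Pi$. These ends have load at most two, so $\ell(Z)\le8\ell(\gamma)$. Let $Q$ consist of:

- every crossed edge with an end in $Z$;
- for each $y\in Z_0$ and each segment $J$ ending at $y$ such that $J-y$ meets $P_y$, the edge of $J$ at its other end.

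A path of $T$ meets at most two components of $T-y$. So the second item contributes at most two edges for each $y$, and $|Q|\le3|Z|$. Hence the separator is small.

It remains to prove (c). Let $e$ be crossed in $D'$, let $B$ be its bridge, and let $x\in X$ be an end of $e$. If $x\in Z$, then $e\in Q$ and $B$ is marked.

Otherwise, follow $T_X$ from $x$ to a nearest vertex $y$ of the nonempty set $Z$. This path uses no edge of $\Pi$, since such edges have both ends in $Z$. Let $J$ be its last segment, running from $y'$ to $y$. The part of the path from $x$ to $y'$ lies in cells whose centers are outside $Z$, so it avoids $C$. Hence $y'$ is a vertex of $B-V(C)$.

If $J-y$ avoids $C$, then $B$ contains the last edge of $J$, which is an edge of $T$ incident with $Z$. If $J-y$ meets $C$, it does so in the cell of $y$, and hence in $P_y$. Then the first edge of $J$ belongs to both $Q$ and $B$. In either case $B$ is marked. ∎

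### 4.3 Step 2: Guessing the Interfaces

We enumerate all small separators. A path of $T$ is determined by its ends, and $|Z|\le\ell(Z)$. So there are $(mk)^{O(\sqrt k)}$ choices.

For each separator, we enumerate all labelings of the marked bridges by $1$ and $2$. The number of marked bridges is at most
$$|Q|+\sum_{z\in Z}\deg_T(z)\le|Q|+L\,\ell(Z)=O(\sqrt k\log N).$$
So this step also has $(mk)^{O(\sqrt k)}$ choices.

A labeling of all bridges is *consistent* if any two overlapping bridges have different labels, unless both are marked. We extend the guessed labels to one consistent labeling, and discard the guess if there is none. This amounts to extending a partial 2-coloring of a graph, which propagation does in polynomial time.

### 4.4 Step 3: Creating Sub-instances

For $i\in\{1,2\}$, let $G_i$ consist of $C$, the bridges labeled $i$, and a new apex vertex joined to every vertex of $C$ by an edge of weight $k+1$. Each $G_i$ has $O(mk)$ edges.

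**Lemma 12.** *For every guess with $\operatorname{cr}(G_1),\operatorname{cr}(G_2)\le k$, we have*
$$\operatorname{cr}(G)\le\operatorname{price}(\Pi)+\operatorname{cr}(G_1)+\operatorname{cr}(G_2).$$

*Proof.* In an optimal drawing of $G_i$, the wheel formed by $C$ and the apex $a$ is uncrossed. Its spokes therefore appear around $a$ in the order of $C$. Redraw each edge $uv$ of $C$ close to the path $uav$, so that the triangle $uav$ is empty. This creates no crossing. Now all bridges lie in the disc bounded by $C$ that does not contain $a$.

Gluing the two discs along $C$ gives a drawing of $G'$ of cost $\operatorname{cr}(G_1)+\operatorname{cr}(G_2)$ in which $C$ is uncrossed. Delete the added paths, restore the original weights, and undo the planarizations. The cost grows by at most $\operatorname{price}(\Pi)$. ∎

The labeling found by propagation need not be that of an optimal drawing. The next lemma shows that this does no harm.

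**Lemma 13.** *If $1\le\operatorname{cr}(G)\le k$, then some guess gives $\operatorname{cr}(G_1),\operatorname{cr}(G_2)\le3k/4$ and*
$$\operatorname{price}(\Pi)+\operatorname{cr}(G_1)+\operatorname{cr}(G_2)\le\operatorname{cr}(G).$$

*Proof.* Take the separator and the drawing $D'$ of Lemma 11. Label each bridge by its side in $D'$. This labeling is consistent: overlapping bridges on the same side cross, so both are marked by (c).

Consider the guess that agrees with this labeling on the marked bridges. It is not discarded, and the algorithm finds some consistent extension. By (b), it suffices to draw the bridges that this extension labels $i$ in a disc bounded by an uncrossed $C$, at cost at most $k_i$. The apex can then be drawn outside.

For the marked bridges labeled $i$, the drawing $D'$ provides such a drawing. We add the unmarked bridges labeled $i$ one at a time, without increasing the cost. Let $B$ be the next one. By (c), $C\cup B$ has a crossing-free drawing in the disc. If $B$ has one attachment, we insert a small copy of $B$ next to it.

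Otherwise, by consistency, $B$ avoids every bridge drawn so far. Assign each of those bridges to an arc of $B$ containing all its attachments. Start from the crossing-free drawing of $C\cup B$. For each arc, take the current subdrawing of the bridges assigned to it, and map it homeomorphically into a thin region along that arc. These regions have disjoint interiors that miss $B$. So no new crossing arises. ∎

### 4.5 Step 4: Conquer

The full algorithm solves $(G,k)$ for any weighted graph $G$ and any $k\ge0$.

1. If $G$ is planar, return $0$. Otherwise, if $k=0$, return $1$.
2. If $G$ is not 2-connected, run the remaining steps on each nonplanar block. Return the minimum of $k+1$ and the sum of the answers.
3. Apply Reduction Rule 1 exhaustively, build $G^*$, and apply Lemma 9. If it concludes that $\operatorname{cr}(G)>k$, return $k+1$.
4. Put $k'=\lfloor3k/4\rfloor$. For each guess that is not discarded, solve $(G_1,k')$ and $(G_2,k')$ recursively. If both answers are at most $k'$, record their sum plus $\operatorname{price}(\Pi)$.
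5. Return the minimum of $k+1$ and the recorded values.

### 4.6 Proof of Correctness

*Proof of Theorem 1.* We use induction on $k$. Lines 1–3 are correct by additivity over blocks and by Lemmas 7 and 9. By Lemma 12, every recorded value is at least $\operatorname{cr}(G)$. By Lemma 13, the value $\operatorname{cr}(G)$ is recorded whenever it is at most $k$. So the answer is correct.

Let $\tau(m,k)$ bound the running time on graphs with at most $m\ge2$ edges and no isolated vertices. Then $\tau(m,0)=m^{O(1)}$. For some absolute constant $c$ and all $k\ge1$,
$$\tau(m,k)\le(mk)^{c\sqrt k}\bigl(1+\tau(cmk,\lfloor3k/4\rfloor)\bigr).$$
At depth $j$, the parameter is at most $(3/4)^jk$ and the graph has at most $m(ck)^j$ edges. Therefore
$$\log\tau(m,k)=O\Bigl(\sum_{j\ge0}(3/4)^{j/2}\sqrt k\,\bigl(\log m+(j+1)\log(ck)\bigr)\Bigr)=O\bigl(\sqrt k\log(mk)\bigr).$$
The input graph is simple, so $m\le n^2$ and the running time is $(n+k)^{O(\sqrt k)}$. In the unweighted case we may assume $k\le m^2\le n^4$, which gives $n^{O(\sqrt k)}$. ∎

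## 5 Kernelization for Tanglegrams and Two-Page Drawings

We prove Theorem 3 by compressing both problems to weighted instances of Crossing Number with $k^{O(1)}$ vertices and the same $k$. We use three known results.

**Proposition 14 (Compressed certificates for planarity [15]; see also [10]).** *Given a planar graph $U$ and $X\subseteq V(U)$, one can compute in polynomial time a graph $U'$ of size $O(|X|)$, with $X\subseteq V(U')$, that has the following property. For every graph $F$ sharing only vertices of $X$ with $U$ and $U'$, the graph $U\cup F$ is planar if and only if $U'\cup F$ is planar.*

**Proposition 15 (Cut covering [24]).** *Given a graph and a vertex set $S$, one can find in randomized polynomial time, with exponentially small failure probability, a set of $O(|S|^3)$ vertices that contains a minimum $(A,B)$-vertex cut for all $A,B\subseteq S$. Cuts may intersect $A$ and $B$.*

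**Proposition 16 ([17, 30]).** *Consider $h$ Boolean equations of the form $x\oplus y=b$. The minimum number of violated equations can be approximated within a factor $O(\log h)$ in polynomial time, together with an assignment. Whether this minimum is at most $k$ can be decided in time $2^kh^{O(1)}$.*

**Lemma 17.** *If a weighted graph $G$ has $q$ edges that are not heavy, then $(G,k)$ can be solved in time $(q+k)^{O(\sqrt k)}+|G|^{O(1)}$.*

*Proof.* Let $U$ be the spanning subgraph of heavy edges, and let $X$ be the set of ends of the other edges. If $U$ is not planar, the answer is $k+1$.

For $j\le k$, we have $\operatorname{cr}(G)\le j$ exactly when planarizations of total price at most $j$ turn the non-heavy edges into a graph $F$ with $U\cup F$ planar. Every such $F$ meets $U$ only in $X$. So we may replace $U$ by the graph $U'$ of Proposition 14, with all its edges heavy. The new instance has $O(q)$ vertices and edges, and we apply the algorithm of Section 4. ∎

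*Proof of Theorem 3.* For each problem we define a weighted graph $G$ and a system of equations $x\oplus y=b$. Each equation belongs to a pair of unit edges of $G$. The construction has two properties.

- **(A)** Every assignment gives a drawing of $G$ with one crossing for the pair of each violated equation, and no other crossings.
- **(B)** If $\operatorname{cr}(G)\le k$, then some assignment violates at most $k$ equations.

In both cases the assignments are exactly the layouts, and the violated equations are their crossings.

*Two pages.* Give the input edges weight one, and add a heavy cycle through the vertices in the given order. Each input edge $e$ has a variable $x_e$ for its page. Each pair with alternating ends gives the equation $x_e\oplus x_f=1$. The two sides of the cycle act as the two pages, which proves (A) and (B).

*Tanglegrams.* Give the matching edges weight one. Make the tree edges heavy, and join the two roots by a heavy edge. Each inner node has a variable for the order of its children. Whether two matching edges are inverted depends only on the exclusive or of the variables at their two lowest common ancestors. This gives their equation, and (A) is immediate.

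For (B), the heavy edges form an uncrossed tree. Read the order of the children clockwise in one input tree and counterclockwise in the other, starting from the edge towards the other tree. The ends of an inverted pair then alternate around the heavy tree, so the pair crosses.

*Selecting few equations.* Let $h=n^{O(1)}$ be the number of equations. If $k\le\log_2h$, Proposition 16 solves the instance in polynomial time. Otherwise it lets us either reject or find an assignment that violates a set $E_0$ of $O(k^2)$ equations. After complementing variables, this assignment is all zero, and every equation outside $E_0$ reads $x=y$.

Let $\Gamma$ be the graph on the variables whose edges are these equalities, and let $W$ be the set of variables occurring in $E_0$. Attach $k+1$ pendant edges to each vertex of $W$. Apply Proposition 15 to the line graph, with the pendant edges as $S$. This gives a set $E_1$ of $O(k^9)$ edges.

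Suppose that this computation succeeds and that some assignment violates at most $k$ equations, $j$ of them in $\Gamma$. Let $W_0$ and $W_1$ be the variables of $W$ with values $0$ and $1$. The $j$ violated equalities separate the pendant edges at $W_0$ from those at $W_1$. So $E_1$ contains such a cut $E_2$ of size at most $j\le k$.

Every vertex of $W$ has a pendant edge outside $E_2$. Hence $\Gamma-E_2$ has no path from $W_0$ to $W_1$. Set to $1$ exactly the variables in the components that meet $W_1$. This keeps the values on $W$. So the new assignment violates at most $k$ equations, all of them in $E_0\cup E_1$.

*The compressed instance.* Make heavy every unit edge of $G$ that belongs to no equation of $E_0\cup E_1$. By (A) and the previous paragraph, a yes-instance still has a drawing of cost at most $k$, unless Proposition 15 failed. By (B), a no-instance never has one. Only $O(k^9)$ edges are not heavy, so Lemma 17 finishes the proof. ∎

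## 6 Lower Bound

*Proof of Theorem 4.* The classical reductions through Vertex Cover [21] turn a 3-SAT formula of size $s$ into an instance of Feedback Arc Set with $a=O(s)$ arcs. Here we ask whether the vertex set $V$ of a digraph has a linear order with at most $f\le a$ backward arcs. We may assume that there are no loops or isolated vertices.

Let the arcs be $(u_1,v_1),\dots,(u_a,v_a)$, and form the word
$$\omega=u_1v_1\,u_2v_2\cdots u_av_a\;u_av_a\cdots u_2v_2\,u_1v_1 .$$
Given a linear order of $V$, an *inversion* is a pair of positions $i<j$ with $\omega_i>\omega_j$.

Swapping the two letters of each arc in the second half gives a palindrome. In a palindrome, exactly half of the pairs of positions with different letters are inversions. So its number $I$ of inversions does not depend on the order. Undoing a swap removes one inversion for a forward arc and adds one for a backward arc. Hence an order with $b$ backward arcs gives $\omega$ exactly $I-a+2b$ inversions. Put $k=I-a+2f=O(s^2)$.

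Build a graph from a wheel with rim $z,p_1,\dots,p_{4a}$ and the edges $zv$ for all $v\in V$, all of weight $k+1$. Add a unit edge from $p_i$ to $\omega_i$ for each $i$. Every order of $V$ gives a drawing with one crossing per inversion: place the $p_i$ and $V$ on two parallel lines.

Conversely, consider a drawing of cost at most $k$. The wheel and the edges $zv$ are uncrossed. Every $v\in V$ has at least three neighbors on the rim, so it lies in the face of the wheel bounded by the rim. The edges at $z$ then define an order of $V$ for which the two edges of every inversion have alternating ends, and therefore cross. Thus the crossing number is at most $k$ exactly when some order has at most $f$ backward arcs.

Replacing weights by subdivided parallel edges gives a simple unweighted graph with $s^{O(1)}$ vertices. An $n^{O(k^{1/2-\varepsilon})}$-time algorithm, where we may assume $\varepsilon<1/2$, would solve 3-SAT in time $2^{O(s^{1-2\varepsilon}\log s)}$. This contradicts SH. ∎

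## 7 Conclusion

We have shown that Crossing Number can be solved in time $n^{O(\sqrt k)}$, and that the exponent $1/2$ is optimal under SH. Three questions remain.

- Can the logarithm in Corollary 2 be removed, giving time $2^{O(m)}$?
- Can Theorem 3 be derandomized? Its only random step is Proposition 15.
- Heavy edges also encode one-page drawings and tanglegrams of unbounded degree, so Theorem 1 solves both in time $n^{O(\sqrt k)}$. Can they be solved in time $2^{O(\sqrt k\log k)}n^{O(1)}$? By Lemma 17, it would suffice to find $k^{O(1)}$ edges that include all crossed edges of some optimal drawing.
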